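\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\I}[1]{\mathbf 1\{#1\}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

\title[The power-of-2 front on a ring]{The Power-of-2 Front on a Ring Converges to a Brownian Bridge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Particles which interact through the power-of-2 rule, and choose their
competitors in the whole population, advance as a travelling wave of bounded
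width. We study the same rule, with unit jumps, when $N$ particles are labelled
along a ring and compete only with their two neighbours. This is the greedy
two-choice allocation of balls to bins on a cycle, for which the gap between the
largest and the smallest load has been conjectured to be of order $\sqrt N$. We
prove the conjecture and find the limit law. The stationary configuration, seen
from its barycentre and divided by $\sqrt N$, converges to a multiple of a
centred Brownian bridge, and its evolution converges to the Edwards--Wilkinson
equation. The proof uses neither reversibility nor a formula for the stationary
law. It is based on couplings, and on a comparison with tilted flat fronts across
all time scales.
\end{abstract}

\maketitle

\section{Introduction}

Systems in which an agent is pushed forward when it finds itself behind a
competitor occur in several fields. The positions are local clocks in parallel
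simulation \cite{GMP,GSS}, loads in randomised load balancing \cite{ABKU,PTW},
and heights in surface growth \cite{Family}. In each case the population advances
at a linear speed, and one wants to know how far it spreads around its barycentre
and what shape it takes.

If the competitor is sampled from the whole population, the answer is a travelling
wave. Jonckheere and Shneer \cite{JS} describe this wave, for the
\emph{power-of-2} mechanism among others, by a distributional equation for a
tagged particle. The equation closes because the tagged particle becomes
independent of its competitors. When agents can only consult fixed neighbours this
independence is lost, and there is no closed equation for the profile.

We solve the problem in the basic case of local interaction. There are $N$
particles labelled along a ring. Each compares itself with its two neighbours at
Poisson times, and moves up by one if it is the lower of the pair, ties being
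settled by a fair coin. The speed is the same as in the mean-field model. The
width of the front has been an open question since the work of Peres, Talwar and
Wieder \cite{PTW}, whose bounds are of orders $\log N$ and $N\log N$. Simulations
point to $\sqrt N$ \cite{ANS,BF}.

\subsection*{The two perturbations}

In place of a tagged particle we follow two small perturbations of the system. The
first adds one unit to the difference between two neighbours. This unit, a
\emph{second-class particle}, performs a symmetric random walk on the edges of the
ring, but it can move only while the two ends of its edge are almost level. The
second adds one unit to a single position. This \emph{bump} spreads into an
interval whose ends are second-class particles, and it measures the effect of one
jump on the future of the system.

A second-class particle never moves faster than a simple random walk. The
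difficulty is to show that it is not much slower, since it could be held for long
periods on steep edges. Our main observation is that the first fact can be used to
prove the second. Since bumps travel at most diffusively, the flux through an edge
is concentrated. A difference between the fluxes of two fronts forces their
gradients to become ordered. The stationary front is thereby enclosed, locally,
between fronts which were flat a short time ago, and for those the concentration
of the flux rules out edges that stay steep.

\subsection*{Main results}

Theorem~\ref{thm:main} states that the stationary positions $h(x)$, seen from
their barycentre $\bar h$, satisfy
\[
\Bigl(\frac{h(Nu)-\bar h}{\sqrt N}\Bigr)_{0\le u\le1}\ \Longrightarrow\
\frac1{\sqrt\kappa}\Bigl(B(u)-\int_0^1B\Bigr)_{0\le u\le1}
\]
in the uniform topology. Here $B$ is a standard Brownian bridge and $\kappa>0$ is
the diffusion constant of a second-class particle. On the time scale $N^2$ the
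profile follows the Edwards--Wilkinson equation. For the greedy allocation process
on the cycle, Corollary~\ref{cor:gap} shows that the expected gap is $O(\sqrt N)$
after any number of balls, and is asymptotic to $\sqrt{\pi N/(2\kappa)}$ in the
long run.

The central estimate is Proposition~\ref{prop:local}: uniformly in $N$, the time
one has to wait until two given neighbours are level has a tail which decays
faster than any power. The constant $\kappa$ is constructed in
Proposition~\ref{prop:kappa}.

\subsection*{Organisation}
Section~\ref{sec:model} defines the model, reviews earlier work and states the
theorem. Section~\ref{sec:couplings} introduces the couplings, and
Section~\ref{sec:flat} carries out the comparison with flat fronts.
Section~\ref{sec:kappa} treats the second-class particle, and
Section~\ref{sec:proof} completes the proof. Appendix~\ref{app} contains a
small-ball estimate for martingales.

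\section{The power-of-2 system on a ring and its profile}\label{sec:model}

\subsection{The model}

Let $N\ge3$. Particle $x\in\Z_N=\Z/N\Z$ has position $h(x)\in\Z$. It inspects each
of its two neighbours at rate $1$. It moves up by one if it is strictly below the
inspected neighbour, and with probability $\frac12$ if the two are level. We call
$\{x,x+1\}$ the \emph{edge} $x$, and put
\[
\eta(x)=h(x+1)-h(x),\qquad \sigma(x)=\sgn\eta(x)\in\{-1,0,1\}.
\]
Particle $x$ then jumps at rate
\begin{equation}\label{eq:rate}
\lambda(x)=1+\tfrac12\bigl(\sigma(x)-\sigma(x-1)\bigr)\in[0,2].
\end{equation}
The total rate is $N$, so the barycentre $\bar h$ has speed $1$. The following
examples place the model in the literature.

\begin{example}[Mean-field power-of-2]
Suppose that the competitor is uniform among all the particles. Apart from the rule
for ties, this is Example~3 of \cite{JS}, with jumps $X\equiv1$, interaction rate
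$2$ and no L\'evy driver. Mean-field limits and travelling waves for such
rank-based systems are studied in \cite{GMP,GSS}, the convergence of their
stationary laws in \cite{Stolyar}, and the profile of the wave in \cite{JS}.
\end{example}

\begin{example}[Greedy allocation on a cycle]\label{ex:greedy}
The jump chain of $h$ chooses a uniform edge and puts a ball in the less loaded of
its two bins, with a fair coin for ties. Allocation on graphs was introduced in
\cite{KP}. The general results of \cite{PTW} place the long-run gap on the cycle
between the orders $\log N$ and $N\log N$. Alistarh, Nadiradze and Sabour
\cite{ANS} obtained $O(\sqrt N\log N)$ for a different process, in which the two
loads are also averaged. Bansal and Feldheim \cite{BF} obtained a polylogarithmic
gap with a non-greedy strategy. For the greedy strategy they discuss the
conjectured order $\sqrt N$ and the expected Gaussian form of the profile. We know
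of no earlier proof of the upper bound $O(\sqrt N)$ or of a limit law.
\end{example}

\begin{example}[Surface growth]
Read as a height function, $h$ is a variant of deposition with surface relaxation
\cite{Family}, which is expected to be described at large scales by the
Edwards--Wilkinson equation \cite{EW}. The gradients form a process of misanthrope
type \cite{CT}. For reversible interface models with a Gibbs stationary law,
Gaussian limits were obtained in \cite{NS,GOS} by representing covariances through
a random walk in a dynamic environment. Our use of bumps is modelled on that idea.
\end{example}

We begin with a rough bound, given by the exponential potential of \cite{PTW}.

\begin{lemma}\label{lem:stat}
The recentred process $h-\bar h$ has a unique stationary law $\pi_N$, and
$\E_{\pi_N}\exp\bigl(\pm(h(0)-\bar h)/(6N)\bigr)\le2$.
\end{lemma}

\begin{proof}
Let $\alpha=\pm1/(6N)$, $v(x)=e^{\alpha(h(x)-\bar h)}$ and $V=\sum_xv(x)$. The
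generator satisfies $\mathcal Lv(x)\le v(x)[\alpha(\lambda(x)-1)+3\alpha^2]$. Sum
by parts, and use $\max v\ge V/N$ and $\min v\le1$:
\[\mathcal LV\le-\frac{|\alpha|}2\sum_x|v(x+1)-v(x)|+3\alpha^2V
\le|\alpha|\Bigl(1-\frac V{2N}\Bigr).
\]
A lowest particle can always jump, so the flat configuration can be reached from
every state. Foster's criterion gives a unique stationary law with $\E V\le2N$.
By uniqueness it is invariant under rotations of the ring.
\end{proof}

\subsection{The stationary profile}

For the system in its stationary regime put
\[
Y^N_t(u)=N^{-1/2}\bigl(h_{N^2t}(Nu)-\bar h_{N^2t}\bigr),\qquad u\in\T=\mathbb R/\Z,
\]
with linear interpolation between the points of $N^{-1}\Z$.

\begin{theorem}[Scaling limit of the front]\label{thm:main}
There is a constant $\kappa\in(0,1]$ for which the following hold as $N\to\infty$.
\begin{enumerate}
\item[(a)] $Y^N_0$ converges in law in $C(\T)$ to $\kappa^{-1/2}(B-\int_0^1B)$,
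where $B$ is a standard Brownian bridge. Moreover
$\sup_N\E\|Y^N_0\|_\infty^p<\infty$ for every $p\ge1$.
\item[(b)] The finite-dimensional distributions of the $C(\T)$-valued process
$Y^N$ converge to those of the stationary solution, with spatial mean zero, of
\begin{equation}\label{eq:EW}
\partial_tY=\frac\kappa2\,\partial_u^2Y+\xi,
\end{equation}
where $\xi$ is space-time white noise with its spatial mean removed.
\end{enumerate}
\end{theorem}

\begin{corollary}[The gap of greedy allocation]\label{cor:gap}
Let $G_m$ be the difference between the largest and the smallest load in
Example~\ref{ex:greedy} after $m$ balls, the bins being initially empty. Then
$\sup_m\E G_m\le C\sqrt N$ for an absolute constant $C$, and
\[
\lim_{N\to\infty}\ \limsup_{m\to\infty}\
\Bigl|\frac{\E G_m}{\sqrt N}-\sqrt{\frac\pi{2\kappa}}\,\Bigr|=0 .
\]
\end{corollary}

\begin{proof}
The total jump rate is constant, so $\pi_N$ is stationary for the jump chain. The
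range of $B$ has mean $\sqrt{\pi/2}$, so by Theorem~\ref{thm:main}(a) the
stationary mean gap is asymptotic to $\sqrt{\pi N/(2\kappa)}$. Run a stationary
copy, with gaps $G'_m$, using the same edges and coins. Each step preserves the
pointwise order and commutes with the addition of constants. Hence
$G_m\le G'_0+G'_m$, which gives the first claim and uniform integrability in $m$.

The recentred chain has period $N$. Along each residue class of $m$ modulo $N$, its
law converges to $\pi_N$ conditioned on the corresponding cyclic class. These $N$
laws are carried into one another in fewer than $N$ steps, during which the
expected maximal number of balls received by a bin is $O(\log N)$. Their mean gaps
therefore differ from that of $\pi_N$ by $O(\log N)$.
\end{proof}

\begin{remark}[The tagged particle]
By Theorem~\ref{thm:main}, a tagged particle seen from the barycentre is
asymptotically Gaussian with variance $N/(12\kappa)$. The empirical measure of the
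rescaled positions converges in law to the occupation measure of
$\kappa^{-1/2}(B-\int B)$. On the ring, this random measure takes the place of the
deterministic wave profile of \cite{JS}.
\end{remark}

\section{Couplings and perturbations}\label{sec:couplings}

We need tilted configurations too. A \emph{front of slope} $\rho\in N^{-1}\Z$ is a
function $h:\Z\to\Z$ with $h(x+N)=h(x)+\rho N$. We put
\[
\osc h=\max_{x,y}|h(x)-h(y)-\rho(x-y)| .
\]
The distance between $x$ and $y$ modulo $N$ is $d(x,y)$, and $\theta_x$ denotes the
shift by $x$.

To every ordered pair of neighbours $(x,y)$ and every $m\in\{0,1\}$ attach a
Poisson clock of rate $\frac12$. The clocks are $N$-periodic and otherwise
independent. When such a clock rings, $h(x)$ increases by one if $h(y)-h(x)\ge m$.
This realises the rates \eqref{eq:rate}. A \emph{solution} is a front evolving in
this way, and all solutions use the same clocks. The \emph{flux} through edge $x$
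is
\[
J_s(x)=\int_0^s\sigma_r(x)\,dr .
\]
Edge $x$ is \emph{blocked} on a time interval if $\eta(x)\ne0$ throughout that
interval. As $\eta(x)$ changes by unit steps, $\sigma(x)$ is then constant.

\medskip
\noindent\textbf{Conventions.} Constants $C,c>0$ never depend on $N$. A
\emph{scale} is a number $t\in[2,N^3]$. An event holds \emph{with overwhelming
probability} (w.o.p.) at scale $t$ if it fails with probability at most $C_pt^{-p}$
for every $p$, uniformly in $N$ and in the sites, times and initial fronts under
consideration. We write $Z\prec z$ if $|Z|\le t^\delta z$ w.o.p.\ for each
$\delta>0$. Our variables have moments bounded by powers of $t$, so for $z\ge1$
this is equivalent to $\|Z\|_p\le C_{p,\delta}t^\delta z$ for all $p$ and $\delta$.

We freely intersect polynomially many such events. In particular, bounds on
positions and fluxes at integer times extend to all times in between. If $E$ holds
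w.o.p., then by Markov's inequality, for each $p$, the conditional probability of
$E^c$ given the past is at most $t^{-p}$ w.o.p.

\subsection{Two orders}

\begin{lemma}\label{lem:order}
Let $h,h'$ be solutions, $w=h'-h$ and $j=\sigma'-\sigma$. For each edge $x$ and each
of its two ends, the value of $w$ at that end moves one unit towards its value at
the other end at rate $|j(x)|/2$. There are no other changes of $w$. Consequently
each of the relations $h\le h'$ and $\eta\le\eta'$ is preserved in time.
\end{lemma}

\begin{proof}
Suppose $w(x+1)\ge w(x)$, that is, $\eta'(x)\ge\eta(x)$. Of the two clocks of
$(x,x+1)$, exactly $1+\sigma(x)$ act on $h$, and these act on $h'$ too. So $j(x)$
of them act on $h'$ alone and raise $w(x)$. Likewise $j(x)$ of the clocks of
$(x+1,x)$ act on $h$ alone and lower $w(x+1)$. The other case is symmetric. Such
moves keep a non-negative $w$ non-negative, and a non-decreasing $w$
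non-decreasing.
\end{proof}

If $\eta'_0=\eta_0+\mathbf 1_{X_0+N\Z}$, then
$\eta'_s=\eta_s+\mathbf 1_{X_s+N\Z}$ for a process $X$ on $\Z$, the
\emph{second-class particle} over $\eta$. It is \emph{active} when
$\eta_s(X_s)\in\{-1,0\}$. While active it jumps by $+1$ and by $-1$ at rate
$\frac12$ each, and otherwise it does not move. Thus $X$ is a martingale whose
bracket is its active time $A_s\le s$.

If $h'_0=h_0+\mathbf 1_{i+N\Z}$, we say that a \emph{bump} has been added at $i$.
Then $w_s$ is the indicator of $(a_s,b_s]+N\Z$, where $a$ and $b$ are the
second-class particles started from $i-1$ and $i$ over the solution with initial
gradient $\eta_0-\mathbf 1_{i+N\Z}$. The bump \emph{dies} when its length
$\ell=b-a$ reaches $0$ or $N$. From then on $w$ is constant and $a,b$ move together.
Until then $\ell$ is a time-changed simple random walk, and $a$ is active whenever
$\eta(a)=0$. In particular $\E\ell_s=1$. The number $n_*$ of jumps of $(a,b)$ up to
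the death satisfies the usual random walk bounds
\begin{equation}\label{eq:srw}
\Prob(n_*\ge n)\le Cn^{-1/2}e^{-cn/N^2},\qquad \E[n_*\wedge n]\le C\sqrt n .
\end{equation}

\subsection{Fluctuations through bumps}

Let $F$ be a flux $J_S(x)$ or a linear function of $h_S$. Let $u_s(i)$ be the
change in the conditional expectation of $F$ when a bump is added to $h_{s-}$ at
$i$. We call it the \emph{influence} of the bump. With
$M_s(i)=h_s(i)-h_0(i)-\int_0^s\lambda_r(i)\,dr$, the Doob martingale of $F$ gives
\begin{equation}\label{eq:doob}
F-\E[F\mid h_0]=\int_0^S\sum_{i\in\Z_N}u_s(i)\,dM_s(i).
\end{equation}
The martingales $M(i)$ are orthogonal, have unit jumps, and have brackets growing
at rate at most $2$. By the Burkholder--Rosenthal inequality, for $p\ge2$,
\begin{equation}\label{eq:BR}
\bigl\|F-\E[F\mid h_0]\bigr\|_p\le
C_p\Bigl\|\int_0^S\sum_{i\in\Z_N}u_s(i)^2\,ds\Bigr\|_{p/2}^{1/2}+C_p\sup|u| .
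\end{equation}

The next lemma holds for all initial fronts, however steep.

\begin{lemma}[Concentration of the flux]\label{lem:flux}
Let $t$ be a scale, $s\le8t$, and $K(y)=\min\{2,Cte^{-|y|/\sqrt t}\}$ with a
suitable $C$, so that $\sum_yK(y)=O(\sqrt t\log t)$.
\begin{enumerate}
\item[(a)] For initial fronts $h,h'$ of the same slope,
\[
|\E_hJ_s(x)-\E_{h'}J_s(x)|\le\sum_{y\in\Z}K(y-x)\,|h(y)-h'(y)| .
\]
\item[(b)] For every initial front $h$, we have $J_s(x)-\E_hJ_s(x)\prec t^{5/6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A bump at $i$ changes $J_s(x)$ by the active time of $a$ on $x+N\Z$ minus that of
$b$. The expected active time of $a$ at $y$ is $\E|a_s-y|-|a_0-y|$, and similarly
for $b$. Since $\bigl||a-y|-|b-y|\bigr|\le\ell$, the expected contribution of a
given $y\in x+N\Z$ is at most $\E\ell_s+1=2$ in absolute value. It is also at most
$8t$ times the probability that $a$ or $b$ visits $y$. That probability is at most
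$Ce^{-|y-i|/\sqrt t}$, by Doob's inequality for $e^{\pm a/\sqrt t}$ and
$e^{\pm b/\sqrt t}$. The influence therefore satisfies
$|u(i)|\le\sum_{y\in x+N\Z}K(y-i)$.

Part (a) follows by passing from $h$ to $h'$ one bump at a time. For (b), we have
$\sum_i|u(i)|\le C\sqrt t\log t$ and
$\max_i|u(i)|\le C(1+\sqrt t/N)\log t\le Ct^{1/6}\log t$. The integral in
\eqref{eq:BR} is thus at most $Ct^{5/3}\log^2t$.
\end{proof}

\begin{lemma}[Range and lifetime of a bump]\label{lem:bump}
Add a bump at $i$ to any front, and let $r>0$ and $\tau\ge1$.
\begin{enumerate}
\item[(a)] $\Prob(w_r(x)=1)\le C/(1+d(i,x))$.
\item[(b)] Let $E$ be the event that some edge visited by $a$ before time $r$ is
blocked, for the unperturbed solution, on a subinterval of $[r/2,r]$ of length
$\tau$. Then
\[
\Prob(\text{the bump is alive at time }r)\le
C\sqrt{\tau/r}\;e^{-cr/(\tau N^2)}+\Prob(E).
\]
\end{enumerate}
\end{lemma}

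\begin{proof}
(a) Let $d=d(i,x)\ge1$. One of the ends must move by $d$ during the life of the
bump. By \eqref{eq:srw} and Doob's inequality, this has probability at most
$\Prob(n_*\ge d^2)+Cd^{-2}\E[n_*\wedge d^2]\le C/d$.

(b) We may assume that $r/\tau$ is large. Cut $[r/2,r]$ into windows of length
$\tau+1$. Outside $E$, and while the bump lives, $a$ is active at some time in the
first $\tau$ units of each window, since otherwise it would sit on a blocked edge.
From the first such time, it jumps within one unit of time with conditional
probability at least $c$. A comparison with a binomial variable shows that, outside
$E$ and an event of probability $Ce^{-cr/\tau}$, a bump alive at time $r$ has made
at least $c'r/\tau$ jumps. Now apply \eqref{eq:srw}.
\end{proof}

We shall combine the two parts of this lemma through the elementary bound
\begin{equation}\label{eq:sum}
\sum_{i\in\Z_N}\min\Bigl\{q,\frac1{1+d(i,x)}\Bigr\}^2\le Cq,\qquad q>0 .
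\end{equation}

\section{Comparison with flat fronts}\label{sec:flat}

\subsection{Flat fronts}

The \emph{flat solution} of slope $\rho$ starts from
$f_\rho(x)=\lfloor\rho x\rfloor$. Its mean flux per unit of time is
\[
\Phi_t(\rho)=\frac1{Nt}\sum_{x\in\Z_N}\E_{f_\rho}J_t(x).
\]
The reflection $x\mapsto-x$ shows that $\Phi_t(-\rho)=-\Phi_t(\rho)$. None of the
exponents below is optimal. What matters in (b) is that $0.46<\frac12$.

\begin{lemma}\label{lem:flat}
Let $t$ be a scale, $s\le8t$ and $-0.9\le\rho\le\rho'\le0.9$. The flat solution of
slope $\rho$ has the following properties.
\begin{enumerate}
\item[(a)] $\E J_s(x)=s\Phi_s(\rho)+O(t^{0.6})$, and
$-Ct^{-0.4}\le\Phi_t(\rho')-\Phi_t(\rho)\le\rho'-\rho+Ct^{-0.4}$.
\item[(b)] W.o.p., edge $x$ is not blocked on any subinterval of $[0,8t]$ of length
$t^{0.84}$. Moreover $h_s(x)-\rho x-s\prec t^{0.46}$.
\item[(c)] $|\Phi_{2t}(\rho)-\Phi_t(\rho)|\le Ct^{-0.03}$.
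\item[(d)] If $\rho\ge0.8$ and $t\ge100$, then $\Phi_t(\rho)\ge0.1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Up to an additive integer, each shift of $f_\rho$ is within $1$ of $f_\rho$.
The first claim then follows from Lemma~\ref{lem:flux}(a). The front
$f_\rho+f_{\rho'-\rho}$ is within $1$ of $f_{\rho'}$, and its gradient dominates
that of $f_\rho$. For ordered gradients $0\le\sigma'-\sigma\le\eta'-\eta$, and the
spatial average of $\eta'-\eta$ remains equal to $\rho'-\rho$. With
Lemma~\ref{lem:flux}(a) this gives the second claim.

(b) The same comparison with $f_0$, for which $\E\sigma_s(x)=0$, bounds the spatial
average of $\E\sigma_s$ by $|\rho|$ in absolute value, at every time. By (a) and
Lemma~\ref{lem:flux}(b), w.o.p.
\[
|J_{s'}(x)-J_s(x)|\le0.9\,(s'-s)+t^{0.835}\qquad\text{for all }s\le s'\le8t .
\]
On a blocked interval the left-hand side equals $s'-s$. This proves the first
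claim.

The influence of a bump at $i$ on the value of $h(x)$ a time $r$ later is
$\Prob(w_r(x)=1)$. It is at most $1/N$, which bounds the probability of reaching
length $N$, plus the probability that the bump is alive. The end $a$ stays within
$t^2$ of $i$ w.o.p. We apply Lemma~\ref{lem:bump}(b) with $\tau=t^{0.84}$ if
$d(i,x)\le t^2$, and Lemma~\ref{lem:bump}(a) for all $i$. By \eqref{eq:sum}, w.o.p.\
the squared influences sum to at most $C(\sqrt{\tau/r}+1/N)$, and they always sum to
at most $C$. As $\sqrt{\tau t}+t/N\le2t^{0.92}$, inequality \eqref{eq:BR} gives
$h_s(x)-\E h_s(x)\prec t^{0.46}$.

Finally $\E h_s(x)=\rho x+s+O(1)$. Indeed this holds for the spatial average, and
$\E h_s(x)-\rho x$ varies by $O(1)$ with $x$, by Lemma~\ref{lem:order} applied to
the shifts of $f_\rho$.

(c) Condition on $h_t$, and compare it with $f_\rho+\lfloor t\rfloor$ by
Lemma~\ref{lem:flux}(a). By (b), the mean fluxes during $[t,2t]$ and $[0,t]$ differ
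by at most $Ct^{0.97}$.

(d) Write $\Phi=\Phi_t(\rho)$, and let $\langle\cdot\rangle$ denote the expectation
averaged over $x\in\Z_N$ and $s\in[0,t]$. For $g_s(x)=h_s(x)-\rho x-s$, summation by
parts gives
\[
\frac d{ds}\,\E\sum_{x\in\Z_N}g_s(x)^2
=N-\E\sum_{x\in\Z_N}\sigma_s(x)\bigl(\eta_s(x)-\rho\bigr).
\]
Hence $\langle|\eta|\rangle-\rho\Phi\le1+1/t$. Let $\eta_-=\max\{-\eta,0\}$. Since
$\langle|\eta|\rangle=\rho+2\langle\eta_-\rangle$, we get
$2\langle\eta_-\rangle\le1-\rho(1-\Phi)+1/t$. A gradient jumps from $0$ to $-1$ at
rate at least $\frac12$, and from $-1$ to $0$ at rate at most $2$. Therefore
$\langle\I{\eta=0}\rangle\le4\langle\eta_-\rangle+2/t$, and
\[
1-\Phi=\langle\I{\eta=0}\rangle+2\langle\I{\eta<0}\rangle
\le6\langle\eta_-\rangle+\frac2t\le3-3\rho(1-\Phi)+\frac5t .
\]
It follows that $1-\Phi\le3.05/3.4<0.9$.
\end{proof}

\subsection{A difference of fluxes orders the gradients}

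The next lemma is the core of the paper. It needs no lower bound on the speed of
second-class particles. Following the crossings of two solutions is an idea which
goes back to \cite{KPP}.

\begin{lemma}[Ordering]\label{lem:compare}
Let $t$ be a scale, and let $|\rho|,|\rho'|\le0.9$ satisfy
\[
\Phi_t(\rho')-\Phi_t(\rho)\ge\tfrac1{200}\,t^{-0.01}.
\]
Let $h$ start at a given time in $[-2t,0]$ from a front of slope $\rho$ and
oscillation at most $2t^{0.45}$. Let $h'$ start from $f_{\rho'}$ at time $0$. Then
for each $x$, w.o.p., $\eta_s(x)\le\eta'_s(x)$ for all $s\in[t,2t]$.
\end{lemma}

\begin{proof}
We may assume that $t$ is large. By Lemma~\ref{lem:flat}(a),
$\varepsilon:=\rho'-\rho\ge ct^{-0.01}$. Put
\[
H=t^{0.465},\qquad D=\lceil2H/\varepsilon\rceil+2\le Ct^{0.475},\qquad z=x-D,
\]
and let $w$ and $j$ be as in Lemma~\ref{lem:order}.

\smallskip
\emph{Step 1: positions and fluxes.} Up to an additive constant, $h$ stays within
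$2t^{0.45}+2$ of the flat solution of slope $\rho$ started at the same time. After
adding an integer to $h$, Lemma~\ref{lem:flat}(b) gives, w.o.p.,
\begin{equation}\label{eq:tube}
|w_s(y)-\varepsilon y|\le H\qquad\text{for }|y-x|\le t,\ 0\le s\le2t .
\end{equation}
Apply Lemma~\ref{lem:flux} conditionally on $h_0$, comparing $h_0$ with $f_\rho$. It
shows that the flux of $h$ through $z$ during $[0,t]$ differs from $t\Phi_t(\rho)$
by a quantity $\prec t^{0.96}$. The same is true for $h'$ and $\rho'$. So w.o.p.
\begin{equation}\label{eq:bigflux}
\int_0^tj_s(z)\,ds\ge ct^{0.99}.
\end{equation}

\smallskip
\emph{Step 2: descents.} A \emph{descent of level} $k\in\Z$ is an edge $y$ with
$w(y)\ge k>w(y+1)$. By Lemma~\ref{lem:order}, the value of $\I{w\ge k}$ at a site
can only change to its value at a neighbouring site. Descents therefore move by
unit steps, may disappear, and are never created.

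Suppose that \eqref{eq:tube} holds and that $\eta_s(x)>\eta'_s(x)$ for some
$s\in[t,2t]$. Then $x$ is at that time a descent of some level $k$ with
$|k-\varepsilon x|\le H$. This descent has existed since time $0$, and by
\eqref{eq:tube} it has stayed in $(z,x+D)$. There are polynomially many choices for
its level and its initial position. It is enough to fix both, to call $\gamma_s$ the
position of the resulting descent, and to show that w.o.p.\ it does not survive in
$(z,x+D)$ up to time $t$.

\smallskip
\emph{Step 3: a mass balance.} Until the descent disappears or leaves $(z,x+D)$,
put
\[
R_s=\sum_{z<y\le\gamma_s}\bigl(w_s(y)-k\bigr).
\]
On \eqref{eq:tube} we have $|R_s|\le CDH\le Ct^{0.94}$. Write
$dw(y)=dU^y+dV^y$, where $U^y$ collects the changes caused by edge $y$, and $V^y$
those caused by edge $y-1$. Their compensators have densities $\frac12j(y)$ and
$-\frac12j(y-1)$.

The clocks of the edge $\gamma$ cannot increase $R$. They either lower $w(\gamma)$
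or raise $w(\gamma+1)$, and when the descent moves, the site which leaves or enters
the sum does so with the value $k$. The clocks of the other edges cannot move the
descent, although they may destroy it. Hence, as long as it survives,
\[
dR_s\le\sum_{z<y<\gamma_{s-}}dU^y_s+\sum_{z<y\le\gamma_{s-}}dV^y_s .
\]
The compensator of the right-hand side telescopes to $-\frac12j_s(z)\,ds$. What
remains is a sum of at most $4D$ martingales, each with jumps bounded by $1$ and
bracket at most $t$ at time $t$. This sum is $\prec D\sqrt t\le Ct^{0.975}$. Thus,
w.o.p., survival up to time $t$ implies
\[
\frac12\int_0^tj_s(z)\,ds\le R_0-R_t+t^{0.98}\le2t^{0.98},
\]
which is incompatible with \eqref{eq:bigflux}.
\end{proof}

\subsection{Descending through the scales}

We now apply Lemma~\ref{lem:compare} repeatedly, halving the time scale and
slightly increasing the flux at each step. Paying for a domination with a small
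increase of a conserved density is known as sprinkling; see \cite{BT} for the
exclusion process.

\begin{proposition}[Local behaviour]\label{prop:local}
Let $S\le N^3$. Let $h_0$ have slope at most $1/N$ in absolute value, and
$\osc h_0\le S^{0.45}$. Let $x$ be any edge.
\begin{enumerate}
\item[(a)] For $1\le T\le S$ and every $p$,
\[
\Prob(\text{edge $x$ is blocked on }[S-T,S])\le C_pT^{-p}.
\]
\item[(b)] Let $T\le S/2$ be a power of two, and let $h^\circ$ start from $f_0$ at
time $S-2T$. Then
\[
\frac1T\int_{S-T}^S\Prob\bigl(\eta_s(x)\ne\eta^\circ_s(x)\bigr)\,ds\le CT^{-1/200}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In both parts we may assume that $T$ is a large power of two with $2T\le S$. Then
$N$ is large too. Let $t_0$ be the largest power of two with $2t_0\le S$. For each
power of two $t\in[T,t_0]$, let $\rho_t$ be the smallest slope in $[0,0.9]$ with
$\Phi_t(\rho_t)\ge t^{-0.01}$. It exists by Lemma~\ref{lem:flat}(d). Since
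$1/N\le t^{-1/3}$, Lemma~\ref{lem:flat}(a) gives
\[
\Phi_t(\rho_t)=t^{-0.01}+O(t^{-1/3}).
\]
Let $h^{(t)}$ start from $f_{\rho_t}$ at time $S-2t$. For $t<t_0$,
Lemma~\ref{lem:flat}(c) gives
\[
\Phi_t(\rho_t)-\Phi_t(\rho_{2t})\ge(1-2^{-0.01})\,t^{-0.01}-Ct^{-0.03}
\ge\tfrac1{200}\,t^{-0.01}.
\]
Lemma~\ref{lem:compare} therefore applies at scale $t$ to the pair
$(h^{(2t)},h^{(t)})$, and orders their gradients at $x$ during $[S-t,S]$. It also
applies at scale $t_0$ to $(h,h^{(t_0)})$. The probabilities of failure sum to at
most $C_pT^{-p}$. Together with the reflected argument, this shows that w.o.p.\ at
scale $T$,
\begin{equation}\label{eq:sandwich}
\eta^-_s(x)\le\eta_s(x)\le\eta^+_s(x)\qquad\text{for all }s\in[S-T,S],
\end{equation}
where $h^\pm$ start from $f_{\pm\rho_T}$ at time $S-2T$.

(a) By Lemma~\ref{lem:flat}(b), w.o.p.\ each of $\eta^\pm(x)$ vanishes somewhere in
$[S-T,S]$. Then $\eta(x)$ is non-positive at one time and non-negative at another,
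so it vanishes too.

(b) Let $j=\sigma^\circ-\sigma$. We have $\eta^-\le\eta^\circ\le\eta^+$ at all
times. By \eqref{eq:sandwich} and Lemma~\ref{lem:flat}(a),(c), for every edge $y$,
\[
\E\int_{S-T}^S|j_s(y)|\,ds\le
C+\E\int_{S-2T}^S\bigl(\sigma^+_s(y)-\sigma^-_s(y)\bigr)\,ds\le CT^{0.99}.
\]
Put $L=T^{1/200}$, and let $S-T\le s\le S-L-1$. Suppose that
$\eta_s(x)\ne\eta^\circ_s(x)$ and that $\eta^\circ(x)$ vanishes during $[s,s+L]$.
Then at some time in that interval $j(y)\ne0$ for some $y$ with $|y-x|\le1$. Indeed,
either the difference of the gradients at $x$ changes, which requires this, or it
is still non-zero when $\eta^\circ(x)=0$. From the first such time, $j(y)$ stays
non-zero for one unit of time with probability at least $c$. Using (a) for
$h^\circ$, we obtain
\[
\Prob\bigl(\eta_s(x)\ne\eta^\circ_s(x)\bigr)\le\frac CL+
C\sum_{|y-x|\le1}\E\int_s^{s+L+1}|j_r(y)|\,dr .
\]
The average over $s\in[S-T,S]$ is therefore at most $C/L+CLT^{-0.01}+CL/T$.
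\end{proof}

The clocks also define the dynamics on the infinite line. Their rates are bounded
and their range is finite. Hence, over a bounded time, the gradients in a finite
window are determined by the data in a larger finite window, except with a small
probability which is uniform in the initial condition and in large $N$. We refer to
this standard fact as \emph{locality}.

\begin{corollary}[Local limit]\label{cor:nu}
There is a shift-ergodic probability measure $\nu$ on $\Z^\Z$ with the following
property. For every event $E$ depending on finitely many gradients,
\[
N^{-1.5}\int_{N^{1.4}}^{N^{1.5}}\Prob(\theta_x\eta_s\in E)\,ds\longrightarrow\nu(E),
\]
uniformly in $x$ and in the initial fronts belonging to
\[
\mathcal C_N=\{h:\ |\text{slope of }h|\le1/N,\ \osc h\le N^{0.6}\}.
\]
\end{corollary}

\begin{proof}
Let $\nu_N^T$ be the law of the gradients of the flat solution of slope $0$,
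averaged over the times in $[T,2T]$. By locality it converges as $N\to\infty$, in
total variation on each finite window. By Lemma~\ref{lem:stat}, a stationary front
has oscillation at most $N^{1.1}$ with probability tending to $1$.
Proposition~\ref{prop:local}(b) with $S=N^3$ then shows that, on a window of $n$
edges, $\pi_N$ and $\nu_N^T$ are within $CnT^{-1/200}+o(1)$ in total variation. So
the marginals of $\pi_N$ form Cauchy sequences, and define a shift-invariant law
$\nu$.

By the same bound and rotation invariance, there is a time $s\le2T$ such that each
stationary gradient agrees, except with probability $CT^{-1/200}+o(1)$, with the
corresponding gradient of a flat solution of age $s$. Distant windows of the latter
are almost independent, by locality. Hence $\nu$ is mixing under shifts.

If $h_0\in\mathcal C_N$, Proposition~\ref{prop:local}(b) applies for every
$S\in[N^{1.4},N^{1.5}]$. Cut this interval into pieces of length $T$, and let
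$N\to\infty$ and then $T\to\infty$.
\end{proof}

\section{The diffusion constant of a second-class particle}\label{sec:kappa}

A second-class particle could favour atypical parts of its environment. As for
balanced random walks \cite{Lawler}, we control this by showing that the
environment seen from the particle is absolutely continuous with respect to $\nu$.
Here the required estimate comes from the collisions of two particles.

\begin{proposition}[Active time]\label{prop:kappa}
There is $\kappa\in(0,1]$ such that, for $t=N^{1.5}$, the active time of a
second-class particle satisfies $\E A_t/t\to\kappa$. The convergence is uniform in
the initial front $h_0\in\mathcal C_N$ and in the starting edge.
\end{proposition}

\begin{proof}
Fix any sequence of initial fronts in $\mathcal C_N$. By translation, let $X_0=0$.
Put $t_1=N^{1.4}$, and let $\mu_N$ be the law of $\theta_{X_s}\eta_s$ averaged over
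$s\in[t_1,t]$.

\smallskip
\emph{Step 1: collisions.} A jump of $X$ to the left is caused by a ring which does
not change $\eta$. The law of $(\eta,X)$ is therefore unchanged if the left jumps
are triggered instead by a private clock of rate $\frac12$, which acts when $X$ is
active. Let $X'$ be a second particle of this kind, also started at $0$, with its
own private clock. Given the $\sigma$-field $\mathcal B$ of the original clocks,
$X$ and $X'$ are independent. Put $p_s(x)=\Prob(X_s=x\mid\mathcal B)$.

The difference $X-X'$ is a martingale with unit jumps. It leaves $0$ at rate $1$
when the two particles are together and active. Hence, for every $r$,
\begin{equation}\label{eq:collision}
\E\int_0^r\I{X_s=X'_s\text{ and }X\text{ is active}}\,ds=\E|X_r-X'_r|\le2\sqrt r .
\end{equation}
Let $\zeta_s(x)=1+\min\{t,\inf\{r\ge0:\eta_{s+r}(x)=0\}\}$. If $X_s=X'_s$ and
$\zeta_s(X_s)\le T\le t$, then the particles are together and active at some time
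in $[s,s+T]$. From the first such time they remain so for one unit of time with
probability at least $c$. By \eqref{eq:collision},
\[
\E\int_0^t\sum_xp_s(x)^2\,\I{\zeta_s(x)\le T}\,ds\le CT\sqrt t .
\]
For $T>t$ this bound is trivial. Summing over dyadic values of $T$ gives
\begin{equation}\label{eq:L2}
\E\int_0^t\sum_xp_s(x)^2\,\zeta_s(x)^{-2}\,ds\le C\sqrt t .
\end{equation}

\smallskip
\emph{Step 2: absolute continuity.} By Proposition~\ref{prop:local}(a),
$\E\zeta_s(x)^4\le C$ for $s\in[t_1,t]$. Let $E$ depend on finitely many gradients,
and let $L\ge1$. We have $\Prob(|X_s|>L\sqrt t)\le L^{-2}$. By \eqref{eq:L2} and the
Cauchy--Schwarz inequality,
\[
\mu_N(E)\le L^{-2}+Ct^{-3/4}\Bigl(\sum_{|x|\le L\sqrt t}\int_{t_1}^t
\E\bigl[\zeta_s(x)^2\,\I{\theta_x\eta_s\in E}\bigr]\,ds\Bigr)^{1/2}.
\]
A second application of that inequality and Corollary~\ref{cor:nu} give
\[
\limsup_N\mu_N(E)\le L^{-2}+C\sqrt L\,\nu(E)^{1/4}.
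\]
So $(\mu_N)$ is tight. Every limit point $\mu$ satisfies the same bound, which
extends to all Borel sets by approximation. Thus $\mu\ll\nu$. By locality, and since
$\mu_N$ is an average over a long time, $\mu$ is invariant for the process
$\theta_{X_s}\eta_s$ on the infinite line.

\smallskip
\emph{Step 3: uniqueness.} While $\eta(x)\ne0$, the modulus $|\eta(x)|$ decreases
at rate at least $1$ and increases at rate at most $1$. So, from any initial
condition, each gradient vanishes at arbitrarily large times, and a second-class
particle jumps infinitely often. In particular
$\kappa:=\mu(\eta(0)\in\{-1,0\})$ is positive. Also, two second-class particles over
the same $\eta$, driven by the original clocks, almost surely coalesce: their
distance is a non-negative martingale which keeps jumping until it vanishes.

Suppose that $\mu$ and $\mu'$ are distinct invariant probability measures, with
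densities $f$ and $f'$ with respect to $\nu$. The positive and negative parts of
$\mu-\mu'$ are invariant too. Let $E_+=\{f>f'\}$ and $E_-=\{f<f'\}$. For
$\nu$-almost every starting point in $E_\pm$, the process $\theta_{X_s}\eta_s$ lies
in $E_\pm$ at all integer times. By ergodicity there is $x$ with
$\nu(E_+\cap\theta_x^{-1}E_-)>0$. On this set, particles started at $0$ and at $x$
could never coalesce, which is a contradiction.

Thus $\mu$, and with it $\kappa$, depends neither on the subsequence nor on the
initial fronts. Finally $\E A_t/t=\mu_N(\eta(0)\in\{-1,0\})+o(1)$.
\end{proof}

\section{The scaling limit of the stationary front}\label{sec:proof}

In this section the system is stationary, $N$ is large, and both the scale and the
time horizon are $S=N^3$. For a front $h$ of slope $0$, let $q_r(h)$ be the maximum
over $i$ of the probability that a bump added to $h$ at $i$ is alive at time $r$.

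\subsection{Typical fronts}

Let $F=\sum_{x\in\Z_N}\phi(x)h_S(x)$, where $\sum\phi=0$ and $\max|\phi|\le1$. Then
\begin{equation}\label{eq:forget}
\bigl\|\E[F\mid h_0]\bigr\|_p\le C_p\qquad\text{for every }p .
\end{equation}
To see this, normalise $\min h_0=0$, and build $h_0$ from $f_0$ by adding at most
$N\osc h_0$ bumps. The intermediate fronts have oscillation at most $\osc h_0$. For
$f_0$ the expectation of $F$ is zero, by rotation invariance. Each bump has
influence at most $1$, and a dead bump does not affect $F$. If $\osc h_0\le N^{1.1}$,
each bump is dead at time $S$ w.o.p., by Proposition~\ref{prop:local}(a) and
Lemma~\ref{lem:bump}(b) with $\tau=N^{0.01}$. The event $\osc h_0>N^{1.1}$
contributes a negligible amount, by Lemma~\ref{lem:stat}.

\begin{lemma}\label{lem:typical}
There is a sequence $\varepsilon_N\to0$ such that a stationary front $h$ has the
following properties w.o.p., in which case we call it \emph{typical}.
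\begin{enumerate}
\item[(a)] With $\tau=N^{0.01}$, for all $r\le S$,
\[
q_r(h)\le C\sqrt{\tau/r}\,e^{-cr/(\tau N^2)}+N^{-100}.
\]
\item[(b)] Add a bump to $h$ at any site. Except with probability $2N^{-100}$, the
active time $A$ of each of its two ends satisfies
\[
|A_{s'}-A_s-\kappa(s'-s)|\le\varepsilon_N(s'-s)
\qquad\text{whenever }0\le s\le s'-N^{1.6}\text{ and }s'\le S .
\]
\item[(c)] $q_r(h)\le Cr^{-1/2}e^{-cr/N^2}+2N^{-100}$ for $N^{1.6}\le r\le S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:stat}, Proposition~\ref{prop:local}(a) and stationarity,
w.o.p.\ no edge is blocked on any subinterval of $[0,S]$ of length $\tau$. Condition
on the initial front and apply Lemma~\ref{lem:bump}(b).

(b) The influence on $h_S(x)-\bar h_S$ of a bump added at $i$ at time $S-r$ is at
most $\min\{q_r(h_{S-r}),C/(1+d(i,x))\}$ in absolute value. The bound in (a) has
integral at most $C\tau N$. By \eqref{eq:BR}, \eqref{eq:sum} and \eqref{eq:forget},
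$\|h(x)-\bar h\|_p\le C_pN^{0.51}$ for all $p$. Hence, w.o.p., the solution started
from $h$ has oscillation at most $N^{0.55}$ throughout $[0,S]$, except with
conditional probability $N^{-100}$.

The ends of the bump are second-class particles over the gradient
$\eta_s-\mathbf 1_{b_s+N\Z}$. On the event just described, the corresponding front
belongs to $\mathcal C_N$ at all times. Cut time into blocks of length $N^{1.5}$. By
Proposition~\ref{prop:kappa}, the conditional expectation of the active time in a
block which starts in $\mathcal C_N$ is $(\kappa+o(1))N^{1.5}$. By Azuma's
inequality, w.o.p.\ the active time in any $n\ge\frac12N^{0.1}$ consecutive blocks
is within $n^{2/3}N^{1.5}$ of the sum of the conditional expectations. This proves
(b).

(c) The number of jumps of $a$ has compensator $A$. The probability that
$A_r\ge\kappa r/2$ while $a$ makes fewer than $\kappa r/4$ jumps is at most
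$e^{-cr}$. Now use (b) and \eqref{eq:srw}.
\end{proof}

All the influences considered below are bounded by $1$. The times at which the
stationary front is not typical therefore contribute $O(N^{-p})$, for every $p$, to
each moment of the integral in \eqref{eq:BR}. We ignore them from now on.

\subsection{Tightness}

\begin{lemma}\label{lem:tight}
There is $\beta>0$ such that $\|Y^N_0(u)-Y^N_0(v)\|_p\le C_p|u-v|^\beta$ for all
$p\ge2$ and all $u,v$.
\end{lemma}

\begin{proof}
Let $d=d(x,y)\ge1$ and $D=\max\{d,N^{0.9}\}$. Consider the influence on
$h_S(x)-h_S(y)$ of a bump added to a typical front at time $S-r$. Let $m_r$ be its
maximal modulus over the site of the bump. By Lemma~\ref{lem:bump}(a) and
\eqref{eq:sum}, the squared influences sum to at most $Cm_r$.

For $r\le2D^2$ we use $m_r\le q_r$. By Lemma~\ref{lem:typical}(a),(c), these times
contribute at most $CN^{0.81}+CD\le CD$ to the integral in \eqref{eq:BR}.

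For $r>2D^2$, note that the bump affects $h_S(x)-h_S(y)$ only if it is alive and one
of its ends is within distance $D$ of $x+N\Z$. Let $T=\min\{r/2,N^2\}$. Condition on
the first $r-T$ units of time, during which the bump has to survive. By
Lemma~\ref{lem:typical}(b), we may apply Lemma~\ref{lem:ball} to each end during the
last $T$ units. This gives, for some $\gamma\in(0,1)$,
\[
m_r\le Cr^{-1/2}e^{-cr/N^2}\bigl(D/\sqrt T\bigr)^\gamma+CN^{-50}.
\]
The integral of this bound over $r\le S$ is at most $CN(D/N)^\gamma$.

Since $D/N\le(d/N)^{1/10}$, inequalities \eqref{eq:BR} and \eqref{eq:forget} give
\[
\|h(x)-h(y)\|_p\le C_p\sqrt N\,(d/N)^{\gamma/20}.
\]
This is the claim for lattice points, and linear interpolation extends it to all
$u,v$.
\end{proof}

As $Y^N_0$ has spatial mean zero, Kolmogorov's criterion shows that $(Y^N_0)$ is
tight in $C(\T)$, and that all moments of $\|Y^N_0\|_\infty$ are bounded.

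\subsection{Identification of the limit}

Fix an integer $k\ne0$. Put $e_k(x)=\exp(-2\pi\mathrm ikx/N)$ and
$\omega_k=2\pi^2k^2\kappa$. The influence of a bump at $i$ on the value of
$\sum_{x\in\Z_N}e_k(x)h(x)$ a time $r$ later is
\[
v_r(i)=\E\sum_{a_r<x\le b_r}e_k(x)=\frac{\E[e_k(b_r)-e_k(a_r)]}{1-e_k(-1)} .
\]
Its modulus is at most $\min\{1,Nq_r\}$. Constants may now depend on $k$.

\begin{lemma}\label{lem:heat}
For every fixed $L$, we have $v_r(i)=e^{-\omega_kr/N^2}e_k(i)+o(1)$, uniformly over
typical fronts, sites $i$ and times $r\le LN^2$.
\end{lemma}

\begin{proof}
Let $\alpha=1-\cos(2\pi k/N)\sim2\pi^2k^2/N^2$. For a second-class particle $X$, the
drift of $e_k(X)$ is $-\alpha e_k(X)\,dA$, so $e_k(X)e^{\alpha A}$ is a martingale.

After the death of the bump, $e_k(b)-e_k(a)$ stays equal to $0$. The expected total
active time of the two ends, before time $r$ and before the death, equals their
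expected number of jumps in that period. By \eqref{eq:srw}, and since the total jump
rate is at most $2$, this is at most $C(1+\sqrt r)$. Therefore
\begin{equation}\label{eq:short}
|v_r(i)-e_k(i)|\le C(1+\sqrt r)/N .
\end{equation}

Fix $\delta>0$ and let $r\ge r_1=\delta N^2$. Apply the martingale property to both
ends between the times $r_1$ and $r$, on the event that the bump is alive at time
$r_1$. By Lemma~\ref{lem:typical}(b), each factor $e^{\alpha(A_r-A_{r_1})}$ may be
replaced by $e^{\omega_k(r-r_1)/N^2}$ with an error $o(1)$, outside an event of
probability $2N^{-100}$. We obtain
\[
e^{\omega_k(r-r_1)/N^2}\,\E[e_k(b_r)-e_k(a_r)]
=\E[e_k(b_{r_1})-e_k(a_{r_1})]+o(1)\,q_{r_1}+O(N^{-100}).
\]
By Lemma~\ref{lem:typical}(c), $q_{r_1}\le C/(\sqrt\delta N)$. Hence
$v_r(i)=e^{-\omega_k(r-r_1)/N^2}v_{r_1}(i)+o(1)$. Combine this with
\eqref{eq:short} and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
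Extend the stationary process to all real times, and put
\[
Z^N_k(t)=N^{-3/2}\sum_{x\in\Z_N}e_k(x)\,h_{N^2t}(x),\qquad
W^N_k(t)=N^{-3/2}\sum_{x\in\Z_N}e_k(x)\,M_{N^2t}(x).
\]
Apply \eqref{eq:doob} over the last $S=N^3$ units of time. The initial term is
negligible by \eqref{eq:forget}. For lags $r\le LN^2$ the influences are given by
Lemma~\ref{lem:heat}. By the bound $|v_r|\le Nq_r$ and Lemma~\ref{lem:typical}(c),
larger lags contribute at most $Ce^{-cL}+o(1)$ to the variance of $Z^N_k(t)$. The
It\^o isometry then gives, for $k\neq0$,
\begin{equation}\label{eq:OU}
Z^N_k(t)-\int_{-\infty}^te^{-\omega_k(t-s)}\,dW^N_k(s)\longrightarrow0
\qquad\text{in }L^2 .
\end{equation}

The martingales $W^N_k$ have jumps of modulus $N^{-3/2}$. By \eqref{eq:rate} and
summation by parts,
\[
\frac d{dt}\langle W^N_k,W^N_l\rangle_t
=\frac1N\sum_{x\in\Z_N}e_{k+l}(x)\,\lambda_{N^2t}(x)=\I{k+l=0}+O(1/N).
\]
By the martingale central limit theorem \cite[Theorem~7.1.4]{EK}, they converge
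jointly to the complex Brownian motions given by the Fourier modes of space-time
white noise. By \eqref{eq:OU}, the finite-dimensional distributions of
$(Z^N_k)_{k\ne0}$ converge to those of stationary Ornstein--Uhlenbeck processes with
rates $\omega_k=\frac\kappa2(2\pi k)^2$. These are the Fourier modes of the
stationary solution of \eqref{eq:EW}.

The $k$-th Fourier coefficient of $Y^N_t$ is $(1+o(1))Z^N_k(t)$, so tightness in
$C(\T)$ gives (b). At a fixed time the limiting modes with $k\ge1$ are independent
complex Gaussian variables of variance $1/(4\pi^2k^2\kappa)$. These are the modes of
$\kappa^{-1/2}(B-\int B)$. Together with the moment bound which follows
Lemma~\ref{lem:tight}, this proves (a).
\end{proof}

\section{Concluding remarks and open problems}

Restricting the power-of-2 interaction to a ring leaves the speed of the front
unchanged, widens the front to order $\sqrt N$, and replaces the travelling wave by
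a Brownian profile. The proof uses the divergence form of the rates
\eqref{eq:rate} and the two orders of Lemma~\ref{lem:order}.

We leave three problems open. First, $\kappa$ is defined through the environment
seen from a second-class particle, and we have no closed formula for it. Second,
the mean-field analysis of \cite{JS} allows a general jump law and a L\'evy driver.
We expect Theorem~\ref{thm:main} to extend to that setting under moment conditions,
but with random jump sizes our coupling no longer preserves the order of the
gradients. Third, that order is a one-dimensional feature. On tori of higher
dimension one expects a Gaussian free field, and the present method does not apply.

\appendix

\section{A small-ball estimate for martingales}\label{app}

Polynomial bounds of the following kind appear in \cite{GPZ}. We prove the version
needed for Lemma~\ref{lem:tight}.

\begin{lemma}\label{lem:ball}
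Let $X$ jump by $+1$ and by $-1$ at rate $\frac12$ each during a predictable set of
active times, and let $A_s$ be its active time up to $s$. Let
$1\le D\le\sqrt T\le N$. Suppose that, outside an event of probability
$\varepsilon$,
\[
A_{s'}-A_s\ge\tfrac\kappa2(s'-s)\qquad
\text{whenever }0\le s\le s'-\tfrac12D^2\text{ and }s'\le T .
\]
Then there are $\gamma\in(0,1)$ and $C$, depending only on $\kappa$, such that for
all $x$,
\[
\Prob\bigl(d(X_T,x)\le D\bigr)\le C\bigl(D/\sqrt T\bigr)^\gamma+C\sqrt\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $L\ge8$, $T_m=TL^{-2m}$ and $Q_m=(X_{T-T_m}-x)/\sqrt{T_m}$. Let $n$ be the last
index with $T_n\ge D^2$. For $m<n$ write $Q_{m+1}=L(Q_m+\Delta_m)$. Given the past,
$\Delta_m$ is centred, has variance at most $1$ and has a bounded fourth moment.
Outside an event of probability $2\varepsilon$, the exceptional event has conditional
probability at most $\frac12$, and then the conditional variance is at least
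$\kappa/8$. In that case H\"older's inequality bounds the equal means of the positive
and negative parts of $\Delta_m$ from below. By the Paley--Zygmund inequality, each of
the events $\pm\Delta_m\ge c_1$ then has conditional probability at least $c_1$, for
some $c_1=c_1(\kappa)\in(0,1)$.

Take $L=8/c_1$ and $f(y)=\min\{1,4/|y|\}$. If $|Q_m|\le4$, then
$f(Q_{m+1})\le\frac12$ with conditional probability at least $c_1$. If $|Q_m|>4$,
Chebyshev's inequality bounds the conditional mean of $f(Q_{m+1})$ by
$4/Q_m^2+8/(L|Q_m|)\le\frac12f(Q_m)$. Hence
\[
\E f(Q_{m+1})\le(1-c_1/2)\,\E f(Q_m)+2\varepsilon .
\]
By Chebyshev's inequality again, $\Prob(|X_T-x|\le D)\le C\,\E f(Q_n)$. This is at most
$\delta:=C(D/\sqrt T)^{2\gamma}+C\varepsilon$ for some $\gamma\in(0,1)$.

Finally, order the points of $x+N\Z$ by their distance from $X_0$. Since $T\le N^2$,
the probability that $X_T$ is within $D$ of the $m$-th point is at most
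$\min\{\delta,C/m^2\}$. These bounds sum to at most $C\sqrt\delta$.
\end{proof}

\end{document}
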